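\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newcommand\rk{\operatorname{rk}}
\newcommand\gr{\operatorname{gr}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Exp{\operatorname{Exp}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Spin{\operatorname{Spin}}
\newcommand\Bun{\operatorname{Bun}}
\newcommand\Parbun{\operatorname{Parbun}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frh{\mathfrak{h}}
\newcommand\me{\mathcal{E}}
\newcommand\mg{\mathcal{G}}
\newcommand\ml{\mathcal{L}}
\newcommand\mv{\mathcal{V}}
\newcommand\mb{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CB}{\mathbb{V}}
\renewcommand{\P}{\mathbb{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
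\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Quantum saturation for arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple, simply-connected complex algebraic group, and let $k_G$ be the least common multiple of the coefficients of its highest root. We prove that $k_G$ is a saturation factor for the genus-zero conformal blocks of $G$, at every level and for any number of marked points. For the spin and symplectic groups outside type A the factor is $2$, which is optimal. The main ingredient is a theorem on quivers: on the base of a generically semistable family of quiver representations, the determinant line bundle has a non-zero section, without passing to a power.
\end{abstract}
\maketitle

\section{Introduction}

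The saturation theorem of Knutson and Tao \cite{KT} says that the eigenvalues of sums of Hermitian matrices govern tensor product invariants of $\SL(n)$ exactly, and not only after scaling. It has been generalized in two directions. Kapovich and Millson \cite{KM} replaced $\SL(n)$ by any simple group $G$, at the cost of scaling the weights by $k_G^2$, where $k_G$ is the least common multiple of the coefficients of the highest root. Belkale \cite{Bel} kept $\SL(n)$, but replaced sums of Hermitian matrices by products of unitary matrices, and invariants by conformal blocks. The latter result is known as quantum saturation.

Belkale and Kiers \cite{BKi} determined the vertices of the multiplicative eigenvalue polytope for any $G$, and proposed quantum saturation for arbitrary groups as a problem for further study. They also found that Belkale's theorem does not extend verbatim: it fails for $\Spin(8)$, although classical saturation holds for that group.

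In this paper we prove a quantum saturation theorem for every simple group, with the factor $k_G$. It implies each of the three saturation theorems above.

\subsection{A note on our methods}
Conformal blocks are dual to sections of line bundles on the moduli stack of parabolic $G$-bundles. A standard way to produce sections is to choose a representation $G\to\SL(V)$ and pull back theta functions \cite{Fal}. The difficulty is that the $G$-bundles may all lie in the base locus of these theta functions. General degree bounds, such as those of \cite{DM}, remove the base locus at the price of a power that grows with $\dim V$.

We show that no power is needed. The pulled back line bundle has a section, though possibly not one that comes from $\SL(V)$. To find it we pass from bundles to quiver representations, in the spirit of \cite{ACK}; the use of quivers for saturation goes back to Derksen and Weyman \cite{DW}. We then degenerate the whole family of representations until the quiver is a forest, where the section is a product of ordinary determinants. Each degeneration is a form of Langton's semistable reduction \cite{Lan}, and is close to Hirai's optimization method for Dieudonn\'e determinants \cite{Hir}. The idea that repeated torus localization leads to trees appears in work of Weist \cite{Wei}.

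\subsection{The polytope $P(s,K)$ and conformal blocks}
Let $G$ be simple and simply-connected, with Borel subgroup $B$ and maximal torus $H\subset B$. Let $K$ be a maximal compact subgroup such that $K\cap H$ is a maximal torus of $K$. Write $\frg$ and $\frh$ for the Lie algebras of $G$ and $H$, $Q$ for the root lattice, and $\theta$ for the highest root. Normalize the invariant form by $(\theta,\theta)=2$, and let $\kappa:\frh^*\to\frh$ be the resulting isomorphism. For a point $\mu$ of the alcove
$$
\mathscr{A}=\{\mu\in\frh : 0\le\alpha(\mu)\le 1\text{ for all positive roots }\alpha\},
$$
let $C(\mu)$ be the conjugacy class of $\Exp(2\pi\sqrt{-1}\,\mu)$ in $K$. For $s\ge3$, the multiplicative eigenvalue polytope $P(s,K)$ consists of the tuples $(\mu_1,\dots,\mu_s)\in\mathscr{A}^s$ with $1\in C(\mu_1)\cdots C(\mu_s)$.

Fix a set $S=\{p_1,\dots,p_s\}$ of distinct points of $\P^1$. Let $\Parbun_G$ be the stack of principal $G$-bundles on $\P^1$ with a reduction to $B$ at each $p_i$. Integral weights $\vec\lambda=(\lambda_1,\dots,\lambda_s)$ and an integer $\ell$ determine a line bundle $\mb(\vec\lambda,\ell)$ on it (see Section \ref{linebundles}). A dominant weight $\lambda$ is \emph{at level $\ell$} if $\lambda(\theta^\vee)\le\ell$. When all the $\lambda_i$ are at level $\ell$, the space of conformal blocks is \cite{LS,Sor}
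$$
\CB(\vec\lambda,\ell)=H^0(\Parbun_G,\mb(\vec\lambda,\ell))^*.
$$
It is a quotient of the space of $G$-coinvariants of $V_{\lambda_1}\otimes\cdots\otimes V_{\lambda_s}$, and equals that space for $\ell$ large \cite{Bea}. The following is known (see \cite{TW} and \cite[Theorem 5.2]{BKq}).

\begin{theorem}\label{asymptotic}
Let $\lambda_1,\dots,\lambda_s$ be dominant integral weights at level $\ell>0$. Then $\CB(N\vec\lambda,N\ell)\ne0$ for some $N\ge1$ if and only if $(\kappa(\lambda_1)/\ell,\dots,\kappa(\lambda_s)/\ell)\in P(s,K)$.
\end{theorem}

\subsection{The quantum saturation theorem}
The values of $k_G$ are as follows.
$$
\begin{array}{c|ccccccccc}
G & A_r & B_r & C_r & D_r & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
k_G & 1 & 2 & 2 & 2 & 6 & 12 & 6 & 12 & 60
\end{array}
$$
Here and below, $r\ge3$ in type B, $r\ge2$ in type C, and $r\ge4$ in type D.

\begin{theorem}\label{main}
Let $\lambda_1,\dots,\lambda_s$ be dominant integral weights at level $\ell>0$, with $\lambda_1+\cdots+\lambda_s\in Q$. The following are equivalent:
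\begin{enumerate}
\item $\CB(N\vec\lambda,N\ell)\ne0$ for some integer $N\ge1$.
\item $(\kappa(\lambda_1)/\ell,\dots,\kappa(\lambda_s)/\ell)\in P(s,K)$.
\item $\CB(k_G\vec\lambda,k_G\ell)\ne0$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is proved in Section \ref{proofmain}. Membership of a rational point in $P(s,K)$ is therefore decided by a single Verlinde number. In particular, on each of the extremal rays constructed in \cite{BKi}, $k_G$ times the first lattice point with weight sum in $Q$ is an effective class.

Call $k\ge1$ a \emph{quantum saturation factor} for $G$ if Theorem \ref{main} holds, for all $s$, $\vec\lambda$ and $\ell$, with $k$ in place of $k_G$. The examples in Section \ref{examples} show that $1$ is such a factor only in type A. Hence:

\begin{corollary}\label{optimal}
In types B, C and D, the least quantum saturation factor is $2$.
\end{corollary}

Taking $\ell$ large in Theorem \ref{main} gives the theorem of Kapovich and Millson, with $k_G$ in place of $k_G^2$.

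\begin{corollary}\label{classical}
Let $\lambda_1,\dots,\lambda_s$ be dominant integral weights with sum in $Q$. If $V_{N\lambda_1}\otimes\cdots\otimes V_{N\lambda_s}$ has a non-zero invariant for some $N\ge1$, then so does $V_{k_G\lambda_1}\otimes\cdots\otimes V_{k_G\lambda_s}$.
\end{corollary}

\begin{remark}
For tensor products, the factor $2$ was obtained for symplectic and odd orthogonal groups by Belkale and Kumar \cite{BKsp}, for all orthogonal and symplectic groups by Sam \cite{Sam}, and for odd spin groups by Hong and Shen \cite{HS}. In simply-laced types the factor for tensor products is conjectured to be $1$. In type D this was proved for small ranks in \cite{KKM,Kie}, and recently for all ranks in \cite{OAI}. These results concern only the large level limit of Theorem \ref{main}. We do not settle that conjecture for $E_7$ or $E_8$, and we do not claim that $k_G$ is the least quantum saturation factor in the exceptional types.
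\end{remark}

\subsection{Effectivity of determinant line bundles}
Let $Y$ be a smooth irreducible algebraic stack, locally of finite type over $\C$.

\begin{definition}\label{system}
A \emph{system} on $Y$ consists of
\begin{enumerate}
\item a finite bipartite graph, possibly with multiple edges, in which each edge $e$ goes from a source $a(e)$ to a target $b(e)$;
\item a vector bundle $U_a$ on $Y$ for each source $a$, and a vector bundle $T_b$ for each target $b$, with $\sum_a\rk U_a=\sum_b\rk T_b$;
\item a homomorphism $A_e:U_{a(e)}\to T_{b(e)}$ for each edge $e$.
\end{enumerate}
Its \emph{determinant line bundle} is
$$
\delta=\bigotimes_b\det T_b\otimes\bigotimes_a(\det U_a)^{-1}.
$$
The system is \emph{semistable at} $y\in Y(\C)$ if $\sum_a\dim U'_a\le\sum_b\dim T'_b$ for all subspaces $U'_a$, $T'_b$ of the fibers at $y$ such that $A_e(U'_{a(e)})\subseteq T'_{b(e)}$ for every $e$.
\end{definition}

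\begin{theorem}\label{effective}
If a system on $Y$ is semistable at one point, then $H^0(Y,\delta)\ne0$.
\end{theorem}

Geometric invariant theory gives a section of some power of $\delta$. The point of Theorem \ref{effective} is that the first power suffices, however special the family may be. It is proved in Section \ref{proofeffective}.

\section{Some preliminaries}

\subsection{Line bundles on $\Parbun_G$}\label{linebundles}
The stack $\Parbun_G$ is smooth and irreducible. For a weight $\lambda$, let $\ml_i(\lambda)$ be the line bundle associated to the $B$-reduction at $p_i$ and the character $-\lambda$. Let $\ml$ be the pullback of the positive generator of the Picard group of $\Bun_G$. Then
$$
\mb(\vec\lambda,\ell)=\ml^{\ell}\otimes\ml_1(\lambda_1)\otimes\cdots\otimes\ml_s(\lambda_s).
$$

For a family $\mathcal{F}$ of vector bundles on $\P^1$, let $D(\mathcal{F})$ be the determinant of cohomology, with fibers $\det H^0(\mathcal{F})^{-1}\otimes\det H^1(\mathcal{F})$.

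Let $V$ be a non-trivial irreducible representation of $G$. Sums over $\chi$ will run over the weights of $V$, counted with multiplicity. The Dynkin index $d_V$ satisfies
\begin{equation}\label{dynkin}
\sum_\chi(\chi,\lambda)\,\chi=d_V\lambda\quad(\lambda\in\frh^*),\qquad\text{and we have}\qquad\sum_\chi\chi=0.
\end{equation}
Let $\mv$ be the vector bundle on $\P^1\times\Parbun_G$ associated to $V$ and the universal $G$-bundle. Its determinant is trivial, since $G$ maps to $\SL(V)$. By \cite{KNR,LS,Sor},
\begin{equation}\label{detcoh}
D(\mv)\cong\ml^{d_V}.
\end{equation}

\subsection{Big open substacks}\label{big}
An open substack of $Y$ is \emph{big} if its complement has codimension at least two. Since $Y$ is smooth, a section of a line bundle on $Y$ over a big open substack extends to $Y$. Also, the kernel and the saturated image of a homomorphism of vector bundles are subbundles over a big open substack. Both statements can be checked on a smooth atlas.

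Principal $G$-bundles on $\P^1$ are classified by dominant cocharacters $\xi$. The bundle $\me_\xi$ forms a stratum of $\Bun_G$ of codimension
$$
h^1(\P^1,\operatorname{ad}\me_\xi)=\sum_{\alpha>0}\max(\alpha(\xi)-1,0),
$$
see \cite{Ram}. Only finitely many strata have codimension at most one. An open substack of $\Parbun_G$ that contains their preimages is big.

\section{Proof of Theorem \ref{effective}}\label{proofeffective}

By Section \ref{big}, we may replace $Y$ by a big open substack any finite number of times. In this section, ``subbundle'' means a subbundle over some big open substack. We always discard the vertices whose bundle is zero and the edges whose map is zero.

\begin{definition}
A \emph{subsystem} is a collection of subbundles $U'_a\subseteq U_a$ and $T'_b\subseteq T_b$ with $A_e(U'_{a(e)})\subseteq T'_{b(e)}$ for all $e$. We write $\rk U'=\sum_a\rk U'_a$ and $\rk T'=\sum_b\rk T'_b$; these need not be equal. The system is \emph{semistable} if $\rk U'\le\rk T'$ for all subsystems.
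\end{definition}

A system that is semistable at one point $y$ is semistable. Indeed, the locus of points whose fiber has compatible subspaces of given dimensions is closed, being the image of a closed substack of a product of Grassmann bundles. If a subsystem with these ranks exists, the locus is dense, so it contains $y$. It therefore suffices to show that $H^0(Y,\delta)\neq 0$ for every semistable system.

\subsection{Forests}

\begin{lemma}\label{forest}
If a system is semistable and its graph is a forest, then $H^0(Y,\delta)\ne0$.
\end{lemma}

\begin{proof}
We use induction on $\rk U$. For the empty system, $\delta$ is trivial. Otherwise semistability rules out isolated vertices, so the forest has a leaf. Let $e$ be the edge at this leaf, with source $a$ and target $b$.

Suppose the leaf is $a$. The kernel of $A_e$, with zero at all other vertices, is a subsystem. Hence $A_e$ is generically injective. Let $T'_b$ be its saturated image. Then $\det A_e$ is a non-zero section of $\delta_1=\det T'_b\otimes(\det U_a)^{-1}$. Form a new system by deleting $a$ and replacing $T_b$ by $T_b/T'_b$. A subsystem of the new system lifts to a subsystem of the old one, by adding $U_a$ and taking the preimage in $T_b$. This raises both ranks by $\rk U_a$, so the new system is semistable.

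Suppose the leaf is $b$. The saturated image of $A_e$, with the whole bundle at all other vertices, is a subsystem. Hence $A_e$ is generically surjective. Let $U'_a$ be its kernel. Then $A_e$ gives a non-zero section of $\delta_1=\det T_b\otimes\det(U_a/U'_a)^{-1}$. Form a new system by deleting $b$ and replacing $U_a$ by $U'_a$. It is semistable, since its subsystems are subsystems of the old one.

In both cases the new graph is a forest, and the new determinant line bundle is $\delta\otimes\delta_1^{-1}$. This has a non-zero section by induction. Since $Y$ is smooth and irreducible, the product of the two sections is non-zero.
\end{proof}

\subsection{Degenerating along an edge}
Fix a semistable system and an edge $e_0$. Set $\epsilon_{e_0}=1$, and $\epsilon_e=0$ for $e\ne e_0$. Consider decreasing filtrations $F^j$, $j\in\Z$, of all the $U_a$ and $T_b$ by subbundles, with $F^j$ equal to the whole bundle for $j\ll0$ and to zero for $j\gg0$. Call $F$ \emph{admissible} if
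$$
A_e(F^jU_{a(e)})\subseteq F^{j-\epsilon_e}T_{b(e)}\quad\text{for all $e$ and $j$.}
$$
For example, the filtration concentrated in degree $0$ is admissible.

An admissible $F$ defines a new system $\gr_F$. Its sources $(a,j)$ carry $\gr^jU_a$, its targets $(b,j)$ carry $\gr^jT_b$, and its edges $(e,j)$ carry the induced maps
$$
\gr^jU_{a(e)}\to\gr^{j-\epsilon_e}T_{b(e)}.
$$
The determinant line bundle of $\gr_F$ is isomorphic to $\delta$.

\begin{lemma}\label{reduction}
There is an admissible filtration $F$ such that $\gr_F$ is semistable.
\end{lemma}

\begin{proof}
Consider the integer
$$
\omega(F)=\sum_{j\in\Z}\bigl(\rk F^jU-\rk F^jT\bigr).
$$
The sum is finite because $\rk U=\rk T$. If $F$ is admissible, then $(F^jU,F^{j-1}T)$ is a subsystem for every $j$. Semistability gives
$$
\omega(F)\le\sum_j\bigl(\rk F^{j-1}T-\rk F^jT\bigr)=\rk T.
$$
So we may choose an admissible $F$ with $\omega(F)$ maximal.

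Let $U'_{a,j}\subseteq\gr^jU_a$ and $T'_{b,j}\subseteq\gr^jT_b$ be a subsystem of $\gr_F$. Define $\widetilde F^{j+1}U_a$ to be the preimage of $U'_{a,j}$ in $F^jU_a$, and $\widetilde F^{j+1}T_b$ to be the preimage of $T'_{b,j}$ in $F^jT_b$. Since $F^{j+1}\subseteq\widetilde F^{j+1}\subseteq F^j$, this is again a decreasing filtration. The subsystem condition says that
$$
A_e(\widetilde F^{j+1}U_{a(e)})\subseteq\widetilde F^{j+1-\epsilon_e}T_{b(e)},
$$
so $\widetilde F$ is admissible. Finally,
$$
\omega(\widetilde F)=\omega(F)+\rk U'-\rk T'.
$$
Maximality gives $\rk U'\le\rk T'$.
\end{proof}

\subsection{Conclusion of the proof}
Suppose the graph of a semistable system contains a cycle. Here orientations are ignored, and a pair of parallel edges counts as a cycle. Choose $e_0$ on this cycle, and replace the system by the semistable system $\gr_F$ of Lemma \ref{reduction}. This changes neither $\delta$ nor $\rk U$. There are two cases.
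\begin{enumerate}
\item Some vertex has two or more non-zero graded pieces. Then the number of vertices increases.
\item Each vertex $v$ is concentrated in a single degree $j(v)$. Then the new graph is a subgraph of the old one with the same vertices, and an edge $e$ survives only if $j(a(e))-j(b(e))=\epsilon_e$. The alternating sum of the left hand sides around our cycle is $0$, while that of the right hand sides is $\pm1$. So the number of edges decreases.
\end{enumerate}
There are never more than $2\rk U$ vertices, so case (1) occurs finitely often. Case (2) cannot occur infinitely many times in a row. The process therefore ends with a semistable system on a forest, and Lemma \ref{forest} completes the proof. \qed

\section{Weightings of a representation}

Let $V$ be as in Section \ref{linebundles}, and put $n=\dim V$. A point of the alcove of $G$ need not map to the alcove of $\SL(V)$. For this reason we use chains of lattices in $V((t))$ rather than flags in $V$. Fix a local coordinate $t$ at each $p_i$.

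\subsection{The bundles $\mv_k$}

\begin{definition}\label{weighting}
Let $N$ be a positive integer. A \emph{weighting of period $N$} is a tuple $c=(c_1,\dots,c_s)$ of integer valued functions on the set of weights of $V$, such that
\begin{equation}\label{admissible}
0\le c_i(\chi+\alpha)-c_i(\chi)\le N
\end{equation}
whenever $\alpha$ is a positive root and $\chi$, $\chi+\alpha$ are weights of $V$.
\end{definition}

For $0\le k\le N-1$, define lattices
$$
\Lambda_{i,k}=\bigoplus_\chi t^{h_{i,k}(\chi)}V[\chi][[t]]\subset V((t)),\qquad h_{i,k}(\chi)=\Bigl\lceil\frac{k-c_i(\chi)}{N}\Bigr\rceil,
$$
where the direct sum is over the distinct weight spaces $V[\chi]$. By \eqref{admissible},
$$
h_{i,k}(\chi+\alpha)\le h_{i,k}(\chi)\le h_{i,k}(\chi+\alpha)+1.
$$
So $\Lambda_{i,k}$ is stable under $\frh[[t]]$, $\frg_\alpha[[t]]$ and $t\frg_{-\alpha}[[t]]$ for all $\alpha>0$. It is therefore stable under the Iwahori subgroup of $G(\C[[t]])$, the preimage of $B$.

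Trivializations of a $G$-bundle on the formal disc at $p_i$ that are compatible with the $B$-reduction form a torsor under this subgroup. We thus obtain vector bundles $\mv_0,\dots,\mv_{N-1}$ on $\P^1\times\Parbun_G$: the bundle $\mv_k$ agrees with $\mv$ away from $S$, and is given by the lattice $\Lambda_{i,k}$ at $p_i$.

We will twice use the elementary identity
\begin{equation}\label{hermite}
\sum_{k=0}^{N-1}\Bigl\lceil\frac{k-x}{N}\Bigr\rceil=N-1-x\qquad(x\in\Z).
\end{equation}

\begin{lemma}\label{class}
Set $\lambda_i^c=\sum_\chi c_i(\chi)\chi$. Then
$$
\bigotimes_{k=0}^{N-1}D(\mv_k)\cong\mb(\vec\lambda^c,Nd_V).
$$
\end{lemma}

\begin{proof}
Choose $h$ large, so that $\mv(-hS)$ is contained in both $\mv$ and $\mv_k$. The Iwahori subgroup acts on the determinant of $\Lambda_{i,k}/t^hV[[t]]$ by the character
$$
\sum_\chi(h-h_{i,k}(\chi))\chi=-\sum_\chi h_{i,k}(\chi)\chi,
$$
and it acts trivially on the determinant of $V[[t]]/t^hV[[t]]$. The definitions of $D$ and of $\ml_i$ each contain an inverse, so
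$$
D(\mv_k)\cong D(\mv)\otimes\bigotimes_i\ml_i\Bigl(-\sum_\chi h_{i,k}(\chi)\chi\Bigr).
$$
Take the product over $k$, and use \eqref{detcoh}, \eqref{hermite} and $\sum\chi=0$.
\end{proof}

\subsection{Weighted degrees}\label{degrees}
Fix a point $y$ of $\Parbun_G$, together with compatible formal trivializations at the $p_i$. Let $E$ be the space of rational sections of $\mv|_y$; it has dimension $n$ over $\C(\P^1)$. Choose a basis $v_1,\dots,v_n$ of $V$ consisting of weight vectors, with weights $\chi_1,\dots,\chi_n$.

In the next definition the $c_i$ may be arbitrary real valued functions.

\begin{definition}
Let $W\subseteq E$ be a subspace of dimension $w$, and let $0\ne\sigma\in\bigwedge^wW$. At $p_i$, expand $\sigma=\sum_Jf_Jv_J$, where $J$ runs over the $w$-element subsets of $\{1,\dots,n\}$ and $v_J=\bigwedge_{j\in J}v_j$. Set
\begin{align*}
\nu_i(\sigma)&=\min_J\Bigl(N\ord f_J+\sum_{j\in J}c_i(\chi_j)\Bigr),\\
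\deg_cW&=N\sum_{q\notin S}\ord_q\sigma+\sum_{i=1}^s\nu_i(\sigma).
\end{align*}
We say that $c$ is \emph{semistable of slope $\eta$ at $y$} if $\deg_cW\le\eta\dim W$ for all $W$, with equality for $W=E$.
\end{definition}

The number $\deg_cW$ does not depend on $\sigma$, because a rational function has as many zeros as poles. Adding a constant to one of the $c_i$ preserves semistability, and adds the same constant to the slope.

\begin{lemma}\label{sumdeg}
Let $c$ be a weighting, and let $W_k$ be the subbundle of $\mv_k|_y$ with generic fiber $W$. Then
$$
\sum_{k=0}^{N-1}\deg W_k=\deg_cW-s(N-1)\dim W.
$$
\end{lemma}

\begin{proof}
Fix $i$. The formula for $\nu_i$ with $w=1$ defines a function on $V((t))$, and $\Lambda_{i,k}=\{\nu_i\ge k\}$.

Choose a non-zero $f_1\in W\otimes\C((t))$, and a coordinate at which the minimum defining $\nu_i(f_1)$ is attained. If $f$ has zero in this coordinate and $g\in\C((t))$, then $\nu_i(gf_1+f)=\min(\nu_i(gf_1),\nu_i(f))$. Pass to the subspace of $W\otimes\C((t))$ on which this coordinate vanishes, and repeat. This gives a triangular basis $f_1,\dots,f_w$ such that, with $x_j=\nu_i(f_j)\in\Z$,
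$$
\nu_i\Bigl(\sum_jg_jf_j\Bigr)=\min_j(N\ord g_j+x_j),\qquad\nu_i(f_1\wedge\cdots\wedge f_w)=\sum_jx_j.
$$
Hence $W_k$ is generated at $p_i$ by the vectors $t^{\lceil(k-x_j)/N\rceil}f_j$.

Write $\sigma=g\,f_1\wedge\cdots\wedge f_w$. As a rational section of $\det W_k$, its order at $p_i$ is $\ord g-\sum_j\lceil(k-x_j)/N\rceil$. By \eqref{hermite}, the sum of these orders over $k$ is $\nu_i(\sigma)-(N-1)w$. At $q\notin S$ the order is $\ord_q\sigma$ for every $k$. Now sum over all points of $\P^1$.
\end{proof}

\section{A criterion for non-vanishing}

\begin{proposition}\label{criterion}
Let $c$ be a weighting of period $N$ which is semistable of integer slope at some point $y$ of $\Parbun_G$. Then $\mb(\vec\lambda^c,Nd_V)$ has a non-zero global section.
\end{proposition}

We prove this by constructing a system to which Theorem \ref{effective} applies.

\subsection{The system}
Let $\eta$ be the slope, and put $\eta'=\eta-s(N-1)\in\Z$. By Lemma \ref{sumdeg}, for all subspaces $W\subseteq E$,
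\begin{equation}\label{ss}
\sum_{k=0}^{N-1}\deg W_k\le\eta'\dim W,\quad\text{with equality for }W=E.
\end{equation}

Let $m$ be a large integer, and let $Y\subseteq\Parbun_G$ be the open substack on which $H^1(\P^1,\mv_k(m))=0$ for all $k$. For a fixed $h$, each $\mv_k$ contains $\mv(-hS)$ with torsion quotient. So, for $m$ large, $Y$ contains all points lying over any given finite set of $G$-bundles. By Section \ref{big}, we may assume that $Y$ is big and contains $y$.

Put $M=\eta'+N(m+1)$, and choose a set $Z\subset\P^1\setminus S$ of $M$ distinct points. We define a system on $Y$ with sources $k=0,\dots,N-1$ and targets $z\in Z$ by
$$
U_k=H^0(\P^1,\mv_k(m)),\qquad T_z=\mv(m)|_z.
$$
There is one edge from each $k$ to each $z$, carrying the evaluation map. By Riemann--Roch and \eqref{ss},
$$
\sum_k\rk U_k=n\eta'+Nn(m+1)=nM=\sum_z\rk T_z.
$$
The line bundle $\det\mv|_q$ on $Y$ is trivial for every $q\in\P^1$. Hence $\det T_z$ is trivial and, twisting at a point outside $S$, we see that $D(\mv_k(m))\cong D(\mv_k)$. By Lemma \ref{class},
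$$
\delta\cong\mb(\vec\lambda^c,Nd_V)|_Y.
$$
Since $Y$ is big, Proposition \ref{criterion} follows from Theorem \ref{effective} and the next lemma.

\subsection{Semistability of the system}

\begin{lemma}
For $m$ large and any choice of $Z$, the system is semistable at $y$.
\end{lemma}

\begin{proof}
We work at $y$ throughout. Let $\mv^+=\sum_k\mv_k$, the sum being taken inside $E$. Choose $C\ge0$ bounding the degrees of all subsheaves of $(\mv^+)^{\oplus N}$. This constant does not depend on $m$, and we assume that
\begin{equation}\label{mlarge}
m+1\ge2C+n|\eta'|.
\end{equation}

Let $U'_k\subseteq U_k$ be subspaces, not all zero. Let $d_z$ be the dimension of the span of their images in $T_z$. We must show that $\sum_k\dim U'_k\le\sum_zd_z$.

Let $\mg_k\subseteq\mv_k$ be the subsheaf for which $\mg_k(m)$ is generated by $U'_k$, and let $w_k$ be its rank. A globally generated bundle on $\P^1$ has no $H^1$, so
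\begin{equation}\label{generated}
\dim U'_k\le\deg\mg_k+w_k(m+1).
\end{equation}
Let $W\subseteq E$ be the sum of the generic fibers of the $\mg_k$, and put $w=\dim W\ge1$. Then $w_k\le w$ and $d_z\le w$.

\emph{Case 1: $w_k=w$ for all $k$.} The torsion sheaf $W_0/\mg_0$ has length at least $w-d_z$ at each $z\in Z$, and $\deg\mg_k\le\deg W_k$ for all $k$. By \eqref{generated} and \eqref{ss},
$$
\sum_k\dim U'_k\le\eta'w-\sum_z(w-d_z)+Nw(m+1)=\sum_zd_z.
$$

\emph{Case 2: $\sum_kw_k\le Nw-1$.} Let $\mg=\sum_k\mg_k\subseteq\mv^+$, and let $W^+$ be its saturation in $\mv^+$. The kernel of $\bigoplus_k\mg_k\to\mg$ has degree at most $C$, and so does $W^+$. Therefore
$$
\sum_z(w-d_z)\le\deg W^+-\deg\mg\le2C-\sum_k\deg\mg_k.
$$
Together with \eqref{generated}, this gives
\begin{align*}
\sum_zd_z-\sum_k\dim U'_k&\ge wM-2C-(Nw-1)(m+1)\\
&=w\eta'+m+1-2C,
\end{align*}
which is non-negative by \eqref{mlarge}.
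\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Clearly (3) implies (1), and (1) implies (2) by Theorem \ref{asymptotic}. Assume (2), and set $\mu_i=\kappa(\lambda_i)/\ell$.

\subsection{A semistable point}
The following is the easy direction of the Mehta--Seshadri correspondence \cite{MS}. We include a proof, which also covers weights on the wall $\theta=1$ of the alcove.

\begin{lemma}\label{unitary}
There is a point $y\in\Parbun_G$, with compatible trivializations at the $p_i$, such that for every $V$ and $N$ the real valued functions $c_i^0(\chi)=N\chi(\mu_i)$ are semistable of slope $0$ at $y$.
\end{lemma}

\begin{proof}
A product of conjugacy classes does not depend on the order of the factors, so $1\in C(\mu_1)^{-1}\cdots C(\mu_s)^{-1}$. Hence there is a flat $K$-bundle on $\P^1\setminus S$ which has, near each $p_i$, a multivalued flat frame $\phi_i$ with monodromy $\Exp(-2\pi\sqrt{-1}\,\mu_i)$. Then $\phi_i\cdot\Exp(\mu_i\log t)$ is a single valued holomorphic frame of the associated $G$-bundle. Use it to extend this bundle over $p_i$, and to define the trivialization and the $B$-reduction there. By GAGA, we obtain a point $y$ of $\Parbun_G$.

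A $K$-invariant Hermitian form on $V$ gives a flat metric on $\mv|_y$ away from $S$. In the chosen frame at $p_i$, the weight spaces are orthogonal, and a constant vector of weight $\chi$ has norm proportional to $|t|^{\chi(\mu_i)}$.

Let $0\ne\sigma\in\bigwedge^wW$. Since the metric is flat, $u=\log\|\sigma\|$ is subharmonic outside a finite set $\Sigma\supseteq S$. In a local coordinate $t$ at $q\in\Sigma$ we have $u=m_q\log|t|+O(1)$, where $m_{p_i}=\nu_i(\sigma)/N$, and $m_q=\ord_q\sigma$ for $q\notin S$. Choose a coordinate $z$ on $\P^1$ with $\infty\notin\Sigma$. The function $u-\sum_qm_q\log|z-q|$ is bounded near $\Sigma$, so it extends to a subharmonic function on $\C$. If $\sum m_q>0$, it tends to $-\infty$ at infinity, contrary to the maximum principle. Thus $\deg_{c^0}W=N\sum m_q\le0$.

For $W=E$, take for $\sigma$ the section given by $v_1\wedge\cdots\wedge v_n$. Then $\deg_{c^0}E=N\sum_i\sum_\chi\chi(\mu_i)=0$.
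\end{proof}

\subsection{Groups not of type B}
Let $\tau\in\{1,2,3\}$ be the ratio of the squared lengths of long and short roots, with $\tau=1$ in the simply-laced case. Every root $\alpha$ has $(\alpha,\alpha)\in\{2,2/\tau\}$, so
\begin{equation}\label{integrality}
\tau(\beta,\lambda)\in\Z\quad\text{for all $\beta\in Q$ and all integral weights $\lambda$.}
\end{equation}
Take $V$ to be the defining representation in the classical types, and a non-trivial representation of least dimension in the exceptional types. The Dynkin indices are as follows (see \cite{LS}).
$$
\begin{array}{c|cccccccc}
G & A_r & C_r & D_r & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
\dim V & r+1 & 2r & 2r & 7 & 26 & 27 & 56 & 248\\
d_V & 1 & 1 & 2 & 2 & 6 & 6 & 12 & 60\\
\tau & 1 & 2 & 1 & 3 & 2 & 1 & 1 & 1
\end{array}
$$
In every column, $\tau d_V=k_G$.

Fix a weight $\chi_0$ of $V$, and set
$$
N=\tau\ell,\qquad c_i(\chi)=\tau(\chi-\chi_0,\lambda_i)=c_i^0(\chi)-\tau(\chi_0,\lambda_i).
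$$
Since $\chi-\chi_0\in Q$, these are integers by \eqref{integrality}. Condition \eqref{admissible} holds because $c_i(\chi+\alpha)-c_i(\chi)=N\alpha(\mu_i)$ and $\mu_i\in\mathscr{A}$. So $c$ is a weighting.

By Lemma \ref{unitary}, $c$ is semistable at $y$, of slope $-\tau(\chi_0,\lambda_1+\cdots+\lambda_s)$. This is an integer, by \eqref{integrality} and the hypothesis $\sum\lambda_i\in Q$. By \eqref{dynkin},
$$
\lambda_i^c=\tau d_V\lambda_i=k_G\lambda_i,\qquad Nd_V=k_G\ell.
$$
Proposition \ref{criterion} now gives (3).

\subsection{Groups of type B}
Let $G=\Spin(2r+1)$, and let $V$ be the vector representation, with weights $0,\pm\varepsilon_1,\dots,\pm\varepsilon_r$. Here $d_V=\tau=2$, so the argument above gives the factor $4$. To reach $2$ we take $N=\ell$, and use the fact that $\lambda_i^c$ does not depend on the value $c_i(0)$.

The coordinates $(\varepsilon_j,\lambda_i)$ of $\lambda_i$ are either all in $\Z$ or all in $\frac12+\Z$. Let $I$ be the set of indices $i$ of the second kind. Since $\sum\lambda_i\in Q$, the number $\eta=|I|/2$ is an integer. For $x\in[0,1]^I$, define
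$$
c_i^x(\chi)=
\begin{cases}
(\chi,\lambda_i) & \text{if } i\notin I,\\
(\chi,\lambda_i)+\frac12 & \text{if } i\in I\text{ and }\chi\ne0,\\
x_i & \text{if } i\in I\text{ and }\chi=0.
\end{cases}
$$
By \eqref{dynkin}, $\sum_\chi c^x_i(\chi)\chi=2\lambda_i$ for all $x$.

If $x\in\{0,1\}^I$, then $c^x$ is a weighting of period $\ell$. Indeed, the only differences in \eqref{admissible} that are not of the form $(\alpha,\lambda_i)$ are the numbers $(\varepsilon_j,\lambda_i)\pm\frac12$ for $i\in I$. These lie in $[0,\ell]$, because all coordinates of $\lambda_i$ are at least $\frac12$ and $(\varepsilon_1+\varepsilon_2,\lambda_i)\le\ell$. By Proposition \ref{criterion}, the following lemma completes the proof of Theorem \ref{main}.

\begin{lemma}
There is an $x\in\{0,1\}^I$ such that $c^x$ is semistable of slope $\eta$ at $y$.
\end{lemma}

\begin{proof}
Write $\deg_x$ for $\deg_{c^x}$. For $i\in I$ we have $\nu_i(\sigma)=\min(A,A'+x_i)$, with $A,A'\in\Z\cup\{\infty\}$ not both infinite. On $[0,1]$ this is an affine function of $x_i$, of slope $0$ or $1$. Hence
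\begin{equation}\label{affine}
\deg_xW=d(W)+\sum_{i\in I}x_i\,m_i(W),\qquad d(W)\in\Z,\quad m_i(W)\in\{0,1\}.
\end{equation}
We record two properties.
\begin{enumerate}
\item[(a)] Each $m_i$ is increasing in $W$, with $m_i(0)=0$ and $m_i(E)=1$. To see this, note that changing $x_i$ from $0$ to $1$ alters exactly one of the lattices $\Lambda_{i,k}$, replacing it by a lattice $\Lambda'$ that contains it with colength one. By Lemma \ref{sumdeg}, $m_i(W)=1$ exactly when $W\otimes\C((t))$ meets $\Lambda'\setminus\Lambda_{i,k}$.
\item[(b)] For subspaces $W$ and $W'$, the affine function
$$
\Delta(x)=\deg_x(W+W')+\deg_x(W\cap W')-\deg_xW-\deg_xW'
$$
is non-negative on $[0,1]^I$. It suffices to check this at the vertices of the cube. There it follows from Lemma \ref{sumdeg}, because $(W\cap W')_k=W_k\cap W'_k$ and $(W+W')_k$ is the saturation of $W_k+W'_k$.
\end{enumerate}

Let $\Pi$ be the set of $x\in[0,1]^I$ such that $c^x$ is semistable of slope $\eta$. It is compact and convex, and it contains $(\frac12,\dots,\frac12)$ by Lemma \ref{unitary}. Let $x$ be an extreme point of $\Pi$. Suppose that $I'=\{i\in I:0<x_i<1\}$ is not empty.

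Call $W$ \emph{tight} if $\deg_xW=\eta\dim W$. If $W$ and $W'$ are tight, then (b) and semistability show that $W+W'$ and $W\cap W'$ are tight, and that $\Delta(x)=0$. Since $\Delta$ is non-negative on the cube, its coefficient of $x_i$ vanishes for each $i\in I'$. Thus, for tight $W$ and $W'$,
\begin{equation}\label{modular}
m_i(W+W')+m_i(W\cap W')=m_i(W)+m_i(W')\qquad(i\in I').
\end{equation}

Choose a maximal chain of tight subspaces $0=W^0\subsetneq\cdots\subsetneq W^p=E$. By (a), each $m_i$ jumps at exactly one step of the chain. By \eqref{affine}, the sum of the $x_i$ whose $m_i$ jump at a given step is an integer. So there are distinct $i,j\in I'$ for which $m_i$ and $m_j$ jump at the same step. The function $f=m_i-m_j$ then vanishes on the chain.

We claim that $f(W)=0$ for every tight $W$. By maximality, the tight subspace $(W\cap W^q)+W^{q-1}$ is $W^{q-1}$ or $W^q$. So \eqref{modular} gives
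$$
f(W\cap W^q)-f(W\cap W^{q-1})=f\bigl((W\cap W^q)+W^{q-1}\bigr)-f(W^{q-1})=0,
$$
and the claim follows by summing over $q$.

Now replace $(x_i,x_j)$ by $(x_i+\epsilon,x_j-\epsilon)$. By the claim, this does not change the degree of any tight subspace, including $E$. For the other subspaces, the positive numbers $\eta\dim W-\deg_xW$ lie in finitely many cosets of $\Z$, so they are bounded away from zero. The new point therefore lies in $\Pi$ for all small $\epsilon$ of either sign. This contradicts the choice of $x$, so $I'$ is empty.
\end{proof}

\section{Examples}\label{examples}

\subsection{A family on which every combination of the arrows is singular}
Let $U=\C^3$, and let $Y$ be the stack of triples $(u_1,u_2,u_3)$ of vectors in $U$, modulo $\operatorname{GL}(U)$. Consider the system with one source $U$, one target $\bigwedge^2U$, and three edges $A_j=u_j\wedge(\cdot)$. It is semistable where the $u_j$ form a basis: a line then generates a plane, and a plane generates all of $\bigwedge^2U$.

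Every linear combination of the $A_j$ is singular, so the usual sections $\det(\sum x_jA_j)$ of $\delta$ vanish identically. Nevertheless $\delta\cong\det U$ has the section $u_1\wedge u_2\wedge u_3$, in agreement with Theorem \ref{effective}.

\subsection{Failure of the factor $1$}
The first example below is the $\Spin(8)$ example of \cite{BKi}, written for a general group. The second extends the example for $\operatorname{Sp}(4)$ in \cite{KLM}. Corollary \ref{optimal} follows from Theorem \ref{main} and this proposition.

\begin{proposition}
If $G$ is not of type A, then $1$ is not a quantum saturation factor for $G$.
\end{proposition}

\begin{proof}
Take $s=3$. Suppose first that $G$ is not of type C, and take $\vec\lambda=(\theta,\theta,\theta)$ and $\ell=2$. There are long roots $\beta_1,\beta_2,\beta_3$ with sum zero. The elements $\Exp(\pi\sqrt{-1}\,\beta_i^\vee)$ lie in $C(\theta^\vee/2)$ and have product $1$. So condition (2) of Theorem \ref{main} holds.

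Outside type A, the only invariant trilinear form on $\frg$, up to scalars, is $([X_1,X_2],X_3)$. By \cite[Proposition 4.3]{Bea}, a form in $\CB(\vec\lambda,\ell)^*$ vanishes on every product of isotypic components for the $\mathfrak{sl}_2$ of $\theta$ whose spins add up to more than $\ell$. Our form is non-zero on three copies of this $\mathfrak{sl}_2$, whose spins add up to $3$. Hence $\CB(\vec\lambda,2)=0$.

In type $C_r$, take $\vec\lambda=(\omega_2,\omega_r,\omega_r)$, whose sum lies in $Q$. Recall the decomposition
$$
V_{\omega_r}\otimes V_{\omega_r}=\C\oplus V_{2\omega_1}\oplus\cdots\oplus V_{2\omega_r}.
$$
It shows that $\vec\lambda$ has no invariants, so $\CB(\vec\lambda,\ell)=0$ for every $\ell$. It also shows that $(2\omega_2,\omega_r,\omega_r)$ and $(0,\omega_r,\omega_r)$ have invariants. Their product, as sections on $(G/B)^3$, is a non-zero invariant for $2\vec\lambda$. Hence $\CB(2\vec\lambda,2\ell)\ne0$ for $\ell$ large.
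\end{proof}

\begin{thebibliography}{KNR94}

\bibitem[AK07]{ACK} L. \'Alvarez-C\'onsul and A. King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. 168 (2007).

\bibitem[Bea96]{Bea} A. Beauville, \emph{Conformal blocks, fusion rules and the Verlinde formula}, Israel Math. Conf. Proc. 9 (1996).

\bibitem[Bel08]{Bel} P. Belkale, \emph{Quantum generalization of the Horn conjecture}, J. Amer. Math. Soc. 21 (2008).

\bibitem[BKi23]{BKi} P. Belkale and J. Kiers, \emph{Vertices in multiplicative eigenvalue problem for arbitrary groups}, arXiv preprint, June 2023.

\bibitem[BKu10]{BKsp} P. Belkale and S. Kumar, \emph{Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups}, J. Algebraic Geom. 19 (2010).

\bibitem[BKu16]{BKq} P. Belkale and S. Kumar, \emph{The multiplicative eigenvalue problem and deformed quantum cohomology}, Adv. Math. 288 (2016).

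\bibitem[DM17]{DM} H. Derksen and V. Makam, \emph{Polynomial degree bounds for matrix semi-invariants}, Adv. Math. 310 (2017).

\bibitem[DW00]{DW} H. Derksen and J. Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. 13 (2000).

\bibitem[Fal93]{Fal} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem[Hir19]{Hir} H. Hirai, \emph{Computing the degree of determinants via discrete convex optimization on Euclidean buildings}, SIAM J. Appl. Algebra Geom. 3 (2019).

\bibitem[HS15]{HS} J. Hong and L. Shen, \emph{Tensor invariants, saturation problems, and Dynkin automorphisms}, Adv. Math. 285 (2015).

\bibitem[KKM09]{KKM} M. Kapovich, S. Kumar and J. J. Millson, \emph{The eigencone and saturation for Spin(8)}, Pure Appl. Math. Q. 5 (2009).

\bibitem[KLM08]{KLM} M. Kapovich, B. Leeb and J. J. Millson, \emph{The generalized triangle inequalities in symmetric spaces and buildings with applications to algebra}, Mem. Amer. Math. Soc. 192 (2008).

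\bibitem[KM08]{KM} M. Kapovich and J. J. Millson, \emph{A path model for geodesics in Euclidean buildings and its applications to representation theory}, Groups Geom. Dyn. 2 (2008).

\bibitem[Kie21]{Kie} J. Kiers, \emph{On the saturation conjecture for Spin$(2n)$}, Exp. Math. 30 (2021).

\bibitem[KT99]{KT} A. Knutson and T. Tao, \emph{The honeycomb model of $GL_n(\C)$ tensor products I: Proof of the saturation conjecture}, J. Amer. Math. Soc. 12 (1999).

\bibitem[KNR94]{KNR} S. Kumar, M. S. Narasimhan and A. Ramanathan, \emph{Infinite Grassmannians and moduli spaces of $G$-bundles}, Math. Ann. 300 (1994).

\bibitem[Lan75]{Lan} S. G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[LS97]{LS} Y. Laszlo and C. Sorger, \emph{The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997).

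\bibitem[MS80]{MS} V. B. Mehta and C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).

\bibitem[OAI26]{OAI} OpenAI, \emph{Tensor saturation for even spin groups}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ram83]{Ram} A. Ramanathan, \emph{Deformations of principal bundles on the projective line}, Invent. Math. 71 (1983).

\bibitem[Sam12]{Sam} S. V. Sam, \emph{Symmetric quivers, invariant theory, and saturation theorems for the classical groups}, Adv. Math. 229 (2012).

\bibitem[Sor99]{Sor} C. Sorger, \emph{On moduli of $G$-bundles on a curve for exceptional $G$}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).

\bibitem[TW03]{TW} C. Teleman and C. Woodward, \emph{Parabolic bundles, products of conjugacy classes and Gromov--Witten invariants}, Ann. Inst. Fourier 53 (2003).

\bibitem[Wei13]{Wei} T. Weist, \emph{Localization in quiver moduli spaces}, Represent. Theory 17 (2013).

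\end{thebibliography}
\end{document}
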